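\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\LL{\mathcal L}
\newcommand\NN{\mathcal N}
\newcommand\XX{\mathcal X}
\newcommand\Mb{\overline{M}}
\newcommand\gw{\operatorname{GW}}
\newcommand\gv{\operatorname{GV}}
\newcommand\dt{\operatorname{DT}}
\newcommand\Ob{\operatorname{Ob}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[BPS structures and a large genus limit]{BPS structures and the large genus limit\\ of Gromov-Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that the genus $g$, degree $d>0$ Gromov-Witten invariants of any projective Calabi-Yau threefold are bounded by $C^{g+d}d^{2g}$. It follows that near a large volume limit, or far out along a flop wall, the Borel transform of the full Gromov-Witten free energy continues meromorphically to a disc whose radius grows linearly with the K\"ahler class. In this disc its singularities are those predicted by Bridgeland's tau function: double poles at the central charges of BPS states, with Donaldson-Thomas invariants as residues. In particular we find the exact large genus asymptotics of the free energy at large volume whenever the Euler characteristic is nonzero.
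\end{abstract}

\maketitle

\section{Introduction and main results}
We begin by stating the problem and our results. Proofs are postponed to the later Sections.

Let $X$ be a smooth complex projective threefold with trivial canonical bundle. Write $\gw(g,\beta)$ for its connected Gromov-Witten invariants, with $\beta\in H_2(X,\Z)$ taken modulo torsion. For a complexified K\"ahler class $\omega_\C$ put $v_\beta=\int_\beta\omega_\C$. The free energy, without its first two terms, is the formal series
\begin{equation*}
F(\lambda)=\sum_{g\geq2}F_g\lambda^{2g-2},\qquad F_g=\sum_\beta \gw(g,\beta)e^{2\pi i v_\beta}.
\end{equation*}

Sheaves of dimension at most $1$ on $X$ give an uncoupled BPS structure (\cite{brid} Section 6). Its active classes have the form $\gamma=(n,\beta)$, with central charge $Z(\gamma)=v_\beta-n$ and spectrum
\begin{equation}\label{spectrum}
\Omega(n,0)=-\chi(X)\quad(n\neq0),\qquad \Omega(n,\pm\beta)=\gv(0,\beta)\quad(\beta>0).
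\end{equation}
Here $\gv(0,\beta)$ is the genus $0$ Gopakumar-Vafa invariant. We take \eqref{spectrum} as a definition. Its agreement with sheaf counting is proved in \cite{js} Section 6.3 for $\beta=0$. For $\beta>0$ it is \cite{js} Conjecture 6.20, which follows from \cite{toda} together with \cite{pardon,ip,diw}. The Donaldson-Thomas invariants are $\dt(\alpha)=\sum_{k|\alpha}\Omega(\alpha/k)/k^2$, and the formal tau function of the associated Riemann-Hilbert problem is given by
\begin{equation}\label{tau}
\log\tau(\lambda)=\sum_{g\geq2}\tau_g\lambda^{2g-2},\qquad \tau_g=\frac{B_{2g}}{4g(2g-2)}\sum_\gamma\frac{\Omega(\gamma)}{(2\pi Z(\gamma))^{2g-2}}.
\end{equation}
Bridgeland and Iwaki (\cite{brid} Section 6.3) identified \eqref{tau} with the contribution to $F$ of the constant maps and of the invariants $\gv(0,\beta)$. Scalise and Stoppa \cite{ss} wrote it as a large rank limit of tau functions of confluent hypergeometric equations.

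These results concern one explicit summand of $F$. One would like to know whether Donaldson-Thomas theory governs $F$ itself. The precise expectation is that $F$ diverges factorially, that its Borel transform
\begin{equation*}
\widehat F(\zeta)=\sum_{g\geq2}F_g\frac{\zeta^{2g-3}}{(2g-3)!}
\end{equation*}
is singular exactly at the central charges of BPS states, and that the Stokes constants are Donaldson-Thomas invariants (see \cite{gkkm,amp,dk}). This is known for the resolved conifold \cite{ps,astt}. The genus $0$ summand and its Riemann-Hilbert problem have been analysed for elliptic fibrations \cite{bt} and for flopping contractions \cite{koseki}. For the full series of a compact threefold, \cite{gkkm,dk} give formal and numerical evidence. The difficulty is to control the sum over all the higher genus Gopakumar-Vafa invariants. Our first result does this.

\begin{thm}\label{thmA} Fix a polarisation of $X$. There is a constant $C$ such that for all $g\geq0$ and all classes $\beta$ of degree $d>0$ we have
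\begin{equation*}
|\gw(g,\beta)|\leq C^{g+d}\,d^{2g}.
\end{equation*}
\end{thm}
The factor $d^{2g}$ is the true order of growth of the multiple covers of a rigid rational curve. It is also the point of the Theorem. The volume of the moduli space of curves suggests a factor $(2g)!$ instead, but such a bound would say nothing about the singularities of $\widehat F$.

To state the consequence, let $L$ be a nef and big line bundle on $X$ whose associated morphism contracts at most finitely many curves. Thus $L$ is either ample or lies on a flop wall of the K\"ahler cone. Consider
\begin{equation*}
\omega_\C=B+i\big(\omega_0+\rho\,c_1(L)\big),
\end{equation*}
where $B$ is any real class and $\omega_0$ is any K\"ahler class.

\begin{thm}\label{thmB} There are constants $c,\rho_0>0$, depending only on $X$ and $L$, such that the following hold for $\rho\geq\rho_0$.
\begin{enumerate}
\item All the series $F_g$, $\tau_g$ converge, and $|F_g-\tau_g|\leq(2g)!\,(c\rho)^{-2g}$ for $g\geq2$. Here $\tau_g$ is summed over $n$ first.
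\item The Borel transform $\widehat F$ converges near $0$ and extends meromorphically to the disc $|\zeta|<c\rho$. Its principal part at any point $A\neq0$ of this disc is
\begin{equation*}
\frac{1}{4\pi^2}\Big(\sum_{\alpha\,|\,4\pi^2iZ(\alpha)=A}\dt(\alpha)\Big)\left(\frac{A}{(\zeta-A)^2}-\frac{1}{\zeta-A}\right).
\end{equation*}
In particular it is holomorphic at $A$ if this sum is empty.
\end{enumerate}
\end{thm}
So on every projective Calabi-Yau threefold the expected relation between resurgence and Donaldson-Thomas theory holds for all the states which stay light as $\rho\to\infty$. These are the $0$-dimensional sheaves and the towers of sheaves on flopping curves. In particular the sum of simple oscillators of \cite{ss} accounts for all the Borel singularities of the complete free energy in the disc.

\begin{cor}\label{corC} Suppose $L$ is ample, $\rho$ is large and $\chi(X)\neq0$. Then $F(\lambda)$ has radius of convergence zero, and as $g\to\infty$
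\begin{equation*}
F_g=(-1)^g\,2\chi(X)\,\frac{(2g-1)\,(2g-3)!}{(2\pi)^{4g-2}}\,\big(1+O(4^{-g})\big).
\end{equation*}
\end{cor}

\begin{rmk} We do not prove the whole resurgence conjecture. The constant $c$ is small, so the disc does not reach the central charges of curves with $L\cdot\beta>0$, nor those of sheaves of dimension $2$ or $3$.
\end{rmk}

The proof of Theorem \ref{thmA} has two parts. Contracted components of stable maps move in families of volume about $(2g)!$, so they must be removed before taking absolute values. We do this by rescaling them, and we recover $\gw(g,\beta)$ from the resulting counts by means of Pardon's reduction to local curves \cite{pardon}. Then we show that the obstruction cone of the new moduli space is a limit of algebraic families of degree $d$ covers of $\PP^1$. The Hurwitz space of such covers has volume about $d^{2g}$.

\begin{rmk} Our rescaled maps are a variant of the unramified maps of Kim, Kresch and Oh \cite{kko}, for which the analogue of Theorem \ref{compare} below is due to Nesterov \cite{nest}. Unlike theirs, our rescaling is local on the source curve. This keeps the rank of the obstruction sheaf linear in $g+d$. The idea of bounding a normal cone by nef intersection numbers and specialisation was used by McLean \cite{mclean}, who obtains genus $0$ bounds for all projective varieties which are factorial in $d$. For bounds in the presence of a torus action see \cite{iritani}.
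\end{rmk}

\noindent\textbf{Plan of the paper.} Section \ref{posSec} collects the positivity results we need and estimates the volume of Hurwitz spaces. Section \ref{rescSec} introduces rescaled maps. Section \ref{localSec} compares them with stable maps, starting from the case of local curves. Section \ref{compactSec} proves Theorem \ref{thmA}, and Section \ref{tauSec} proves Theorem \ref{thmB} and Corollary \ref{corC}.

\section{Positivity and Hurwitz spaces}\label{posSec}
We work with rational coefficients on proper Deligne-Mumford stacks. Inequalities between intersection numbers can be checked on projective covers.

\begin{definition} A vector bundle is negative if its dual is nef. A positive class is a polynomial with nonnegative coefficients in the Chern classes of nef bundles. For an effective conic cycle $Z$ in a negative bundle $E$, let $s(Z)$ be the pushforward to the base of $(1-\xi)^{-1}\cap[\PP(Z\oplus\OO)]$, where $\xi=c_1(\OO(1))$.
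\end{definition}
The class $\xi$ is nef. Positive classes have nonnegative degree on effective cycles, by the theorem of Fulton and Lazarsfeld (\cite{laz} Section 8.3). So $\int\eta\, s(Z)\geq0$ for positive $\eta$.

We also use the following form of B\'ezout's theorem. Suppose $W$ is a union of components of the common zero locus, in an open subset of a variety $M$, of sections of line bundles $L_j$. If $D_j$ and $D_j-L_j$ are nef, then for positive $\eta$
\begin{equation}\label{bezout}
\int_{\overline W}\eta\leq\int_M\eta\prod_j(1+D_j).
\end{equation}
To see this impose the equations one at a time, skipping an equation on those components where it holds identically.

\begin{lem}\label{psiLem} On a space of pointed stable maps to projective space, let $h_i$ be the hyperplane class at the $i$th point. Then $\psi_i+2h_i$ is nef.
\end{lem}
\begin{proof} Restrict to a complete curve in the moduli space. If the $i$th point generically lies on a contracted component, then $\psi_i$ is pulled back from a space of stable curves, where it is nef. Otherwise the first nonvanishing derivative at that point, of order $\mu\geq1$ say, gives a nonzero section of $\mu\psi_i+2h_i$, since $\Omega^1(2)$ is globally generated.
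\end{proof}

\begin{lem}\label{negLem} Let $\pi$ be a family of nodal curves over a proper base, and let $A$ be a nef, relatively ample line bundle. Then $R^1\pi_*A^{-1}$ is negative.
\end{lem}
\begin{proof} We must show that $\pi_*(\omega\otimes A)$ is nef when the base is a smooth curve $M$. After a base change we can normalise along the generic nodes. This removes quotients of the form $A|_{\text{node}}$, which are nef. So assume the generic fibre is smooth. If there were a quotient line bundle $Q$ of negative degree, then $A\otimes\pi^*Q^{-1}$ would be nef and big. Kawamata-Viehweg vanishing would give $H^1(K_M\otimes\pi_*(\omega\otimes A)\otimes Q^{-1})=0$. But this group surjects onto $H^1(K_M)$.
\end{proof}

\begin{lem}\label{graphLem} Let $\varphi\!:E'\to E$ be a generically surjective map of negative bundles over an irreducible base $M$. Let $Z\subset E$ be an effective conic cycle whose components dominate $M$. Write $Z'$ and $K$ for the closures in $E'$ of the generic preimages of $Z$ and of $0$. Then for positive $\eta$
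\begin{equation*}
\int\eta\,c(E^\vee)s(Z)\leq\int\eta\,c(E'^\vee)s(Z'),\qquad \int\eta\,s(K)\leq\int\eta\,s(E').
\end{equation*}
\end{lem}
\begin{proof} We use MacPherson's graph construction (\cite{fulton} Section 18.1). The graphs of $t\varphi$, $t\in\C$, form a family of copies of $M$ in the Grassmann bundle of $E'\oplus E$. The tautological subbundle is negative, and over each copy it contains a copy of $Z'$. The two right hand sides are therefore intersection numbers which are constant in $t$. One component of the limit at $t=\infty$ is a modification of $M$ on which $K$ is a subbundle, the tautological bundle is $K\oplus E$, and the cone is $K\times_MZ$. All other components contribute nonnegatively. Now discard the terms of positive degree in $c(K^\vee)$ and $s(K)$ to get the first inequality. For the second take $Z=E$ and discard the terms of positive degree in $s(E)$.
\end{proof}

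Let $S\subset\Mb_{g,n}(\PP^1,d)$ be the closure of the locus of maps from smooth curves, with $n\geq1$, $d\geq2$. It is irreducible of dimension $N=r+n$, where $r=2g-2+2d$. Put $\Psi_i=\psi_i+3h_i$.

\begin{prop}\label{volume} Every monomial of degree $N$ in the $\Psi_i$ has degree at most $120^N\,n!\,d^{2g+2}$ on $S$.
\end{prop}
\begin{proof} Let $H$ be the simple Hurwitz number, so that $d!H$ counts the transitive factorisations of the identity into $r$ transpositions. We first show
\begin{equation}\label{hurwitz}
H\leq4^rd^{4g+2d}.
\end{equation}
Choose $d-1$ factors forming a spanning tree and bring them to the front by braid moves. Their product is a $d$-cycle, so the remaining factors are still transitive, and we can bring forward a second spanning tree. The moves are determined by two subsets of $\{1,\ldots,r\}$. There are $d^{d-2}(d-1)!$ choices for the first ordered tree and at most $d^{4g}$ for the last $2g$ factors. These determine the product of the second tree, and a $d$-cycle has $d^{d-2}$ minimal factorisations. This gives \eqref{hurwitz}.

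Let $T$ be the pullback of the hyperplane class under the branch morphism $S\to\PP^r$ of \cite{fanP}, and put $\Theta=T+\sum_ih_i$. Then $\Theta$ is nef and $\Theta^N=N!\,Hd^n/r!$. Define the slope of a divisor by $\mu(D)=D\Theta^{N-1}/\Theta^N$. Clearly $\mu(h_i)=1/N$. Next we have
\begin{gather*}
\psi_iT^r\prod_{l\neq i}h_l=(2g-3+n)Hd^{n-1},\\
\psi_iT^r\prod_{l\neq j}h_l=Hd^{n-1}\quad(j\neq i),\qquad \psi_iT^{r-1}\prod_lh_l=Hd^{n-1}.
\end{gather*}
In the first two cases one point moves on a fixed cover. In the third, $\psi_i$ is represented by the vanishing of the derivative of the map at the $i$th point, which fixes the last branch point and the sheet. Hence
\begin{equation*}
\mu(\psi_i)=\frac{(2g-3+n)+(n-1)+r}{Nd}\leq\frac2d,\qquad \mu(\Psi_i)\leq\frac5d.
\end{equation*}
For nef $D$ the Khovanskii-Teissier inequality (\cite{laz} Section 1.6) gives $D^N\leq\mu(D)^N\Theta^N$. Applying it to the sum of the factors of our monomial $D_1\cdots D_N$ we find
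\begin{equation*}
D_1\cdots D_N\leq\frac{(\sum_jD_j)^N}{N!}\leq\Big(\frac{5N}{d}\Big)^N\frac{Hd^n}{r!}\leq(10e)^N\,n!\,\frac{H}{d^r}.
\end{equation*}
The claim follows from \eqref{hurwitz}.
\end{proof}

\section{Rescaled maps}\label{rescSec}
In this Section $X$ is any smooth threefold. For a nodal curve we write $T_C=\omega_C^{-1}$.

Let $\mathfrak L$ be the stack of unmarked genus $g$ prestable curves with a logarithmic map to an expansion of the pair $([\mathbb A^1/\mathbb G_m],B\mathbb G_m)$, in Kim's formulation \cite{kim,amw}. We call its objects levelled curves. We only need the following standard facts about them.
\begin{enumerate}
\item[(L1)] Near a point of the base there are functions $t_1,\ldots,t_\ell$ vanishing at that point, and each component of the fibre has a level in $\{0,\ldots,\ell\}$. A node either joins equal levels or joins levels $j-1$ and $j$. In the second case it has a multiplicity $\mu\geq1$ and an equation $uv=\sigma$ with $\sigma^\mu=t_j$, where $u$ is the coordinate on level $j-1$.
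\item[(L2)] The curve carries a line bundle $\LL=\bigotimes_j\LL_j$ and a map $\epsilon\!:\LL\to\OO$. The $j$th factor of $\epsilon$ sends a local generator to $1$ on levels less than $j$, to $t_j$ on levels at least $j$, and to $u^\mu$ at the nodes in between. The last two generators differ by $v^\mu$.
\item[(L3)] The stack $\mathfrak L$ has dimension $3g-3$. It is smooth over a smooth toric stack $\mathfrak T$ which records the smoothing parameters of the nodes.
\item[(L4)] Call a rational component with just two nodes, one above and one below, of equal multiplicity, a trivial cylinder. Fix a family of triples $(C,\LL,\epsilon)$. The levelled curves which induce it after contracting some trivial cylinders, and in which no level is entirely contracted, form a proper Deligne-Mumford stack over the base.
\end{enumerate}
A bubble of level $j\geq1$ is a connected component of the part of the curve of level at least $j$. Its degree is the sum of the multiplicities of the nodes joining it to level $j-1$.

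Let $U$ be smooth over a base, with a section $c$, and let $t$ be a function on the base. Write $U[c,t]\to U$ for the pullback by $t$ of the deformation to the normal cone of $c$. In local coordinates it is the substitution $w=c+tw'$.

\begin{definition} A system of centres for a levelled curve is given, locally on the base, as follows. Level $0$ is assigned the constant family $X$. If $b$ is a bubble of level $j$, and $U$ is the space assigned to the bubble of level $j-1$ containing it (or to level $0$), choose a section $c_b$ of $U$ and assign to $b$ the space $U_b=U[c_b,t_j]$. An isomorphism between two choices $c_b$, $c_b'$ is a lift of $c_b'$ to $U_b$. It identifies the two spaces assigned to $b$.
\end{definition}
When $t_j$ is invertible the choice at level $j$ is unique up to unique isomorphism, so the definition is compatible with generisation. Each step is the quotient of a smooth threefold by a smooth groupoid of relative dimension $3$. Thus levelled curves with centres form a stack $\mathfrak B$, smooth of relative dimension $0$ over $\mathfrak L$.

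The universal curve $C$ over $\mathfrak B$ carries a smooth family $\XX\to C$ with a map to $X$. It equals $X\times C$ on level $0$, it equals $U_b\times C$ on the top level of $b$, and it equals $(U\times C)[c_b,u^\mu]$ at the nodes above $b$. These pieces glue because $u^\mu v^\mu=t_j$. The relative tangent bundle of $\XX$ is $\LL\otimes T_X$.

A section of $\XX$ induces a map $f\!:C\to X$ which in coordinates has the form $c+t_1\cdots t_jw'$, or $c+t_1\cdots t_{j-1}u^\mu w'$ at a node, with $c$ constant along the curve. Differentiating we get a canonical map
\begin{equation*}
\alpha\!:T_C\to\LL\otimes f^*T_X,\qquad \epsilon\alpha=df.
\end{equation*}

\begin{definition} A rescaled map is a levelled curve with centres and a section of $\XX$, such that $f$ is nonconstant, $\alpha$ is nowhere zero, no bubble has degree $1$, and no level consists only of trivial cylinders. We write $\NN=\NN_g(X,\beta)$ for the stack of rescaled maps of class $\beta$.
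\end{definition}
As an open substack of a stack of sections, $\NN$ has a perfect obstruction theory $R\pi_*(\LL\otimes f^*T_X)$ relative to $\mathfrak B$. Since $\deg\LL=0$ its virtual dimension is $c_1(X)\cdot\beta$.

Let $Y=\PP(T_X)$ be the bundle of tangent lines. The image of $\alpha$ defines the Gauss map $\gamma\!:C\to Y$, and we have
\begin{equation}\label{gauss}
\LL=T_C\otimes\gamma^*\OO_Y(1).
\end{equation}

\begin{prop}\label{proper} Contracting the trivial cylinders makes $\gamma$ stable, and the resulting morphism $\NN\to\Mb_g(Y)$ is proper and of Deligne-Mumford type. In particular $\NN$ is proper over the space of compact $1$-cycles of $X$.
\end{prop}
\begin{proof} No node joins equal levels, since an exact form has no residue and so $\alpha$ would vanish there. By \eqref{gauss} an unstable component of $\gamma$ is then either a trivial cylinder or a line forming a bubble of degree $1$. Conversely the top level of a bubble of degree $1$ is an embedded line. So all the bubbles below it have degree $1$, and the lowest one is unstable for $\gamma$.

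The stable maps $\gamma$ with $\deg\gamma^*\OO_Y(1)=2g-2$ for which $df$ factors through $\gamma^*\OO_Y(-1)$ form a closed substack of $\Mb_g(Y)$. It carries a pair $(\LL,\epsilon)$ defined by \eqref{gauss} and $df$. Let $\NN^+$ be the proper stack over it given by (L4). We claim that $\NN\to\NN^+$ is a closed embedding.

Take a neighbourhood of a bubble of level $1$ and remove its upper nodes. In coordinates on $X$, the map $\alpha$ gives a relative form $\alpha_b$ there with $t_1\alpha_b=df$. A lift of $f$ with derivative $\alpha$ is the same thing as a primitive $w'$ of $\alpha_b$, the centre being $f-t_1w'$. A primitive exists precisely when the periods of $\alpha_b$ vanish, which is a closed condition. Changing it by a constant is an isomorphism of centres. Integrating the expansion in $u,v$ term by term shows that the lift extends over the upper nodes as a section of $\XX$. Repeating the argument level by level proves the claim.

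For the last statement note that the cycle and $g$ bound the degree of $\gamma$.
\end{proof}

\section{Local curves}\label{localSec}
For a projective Calabi-Yau threefold let $N(g,\beta)$ be the degree of $[\NN_g(X,\beta)]^{\rm vir}$. In this Section we prove the following formula.

\begin{thm}\label{compare} For $\beta\neq0$ we have
\begin{equation*}
\sum_g\gw(g,\beta)\lambda^{2g-2}=\sum_gN(g,\beta)\big(2\sin(\lambda/2)\big)^{2g-2}.
\end{equation*}
\end{thm}

We first let $X$ be a local curve, that is the total space of a rank $2$ bundle $Q$ over a smooth projective curve $\Sigma$ of genus $h$. The group $\C^*$ scales the fibres. A map to $X$ is a map $x$ to $\Sigma$, of degree $k$ say, together with a section $y$ of $x^*Q$. The virtual dimension is $\kappa=k(\deg Q+2-2h)$. Let $\gw_Q(g,k)$ and $N_Q(g,k)$ be the equivariant integrals of $1$, with the equivariant parameter set to $1$. We want to show
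\begin{equation}\label{localId}
\sum_g\gw_Q(g,k)\lambda^{2g-2}=\sum_gN_Q(g,k)\lambda^{2g-2}\Big(\frac{\sin(\lambda/2)}{\lambda/2}\Big)^{2g-2+\kappa}.
\end{equation}
Fix $x_0\in\Sigma$. We check \eqref{localId} for very positive twists $Q(ax_0)$ and then interpolate in $a$.

\begin{lem}\label{largeTwist} For fixed $k$, the identity \eqref{localId} holds for $Q(ax_0)$ to any given order in $\lambda$ when $a$ is large.
\end{lem}
\begin{proof} Only finitely many genera are involved. For large $a$, on every smooth cover $x$ of bounded genus and degree, the bundle $x^*Q(ax_0)$ has no $H^1$ and separates points and tangents. So maps of degree $k'$ from smooth curves depend on $k'\kappa/k>0$ parameters. It follows that the images of both moduli spaces in the space of cycles have dimension at most $\kappa$. Outside a subset of smaller dimension they consist of smooth embedded curves $\Gamma$ whose normal bundle has no $H^1$.

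The pushforwards of the virtual classes are therefore determined by their multiplicities at such curves. A bubble of a rescaled map with cycle $\Gamma$ would have degree $1$. So $\Gamma$ counts once for $\NN$, in its own genus $g'$. For stable maps it contributes $\lambda^{2g'-2}(\sin(\lambda/2)/(\lambda/2))^{2g'-2+\kappa}$, by Pandharipande's formula for degenerate contributions \cite{pand}.
\end{proof}

Finite maps from reduced curves to $\Sigma$, of fixed arithmetic genus and degree, form a proper Deligne-Mumford stack \cite{ak}. Let $\overline H$ be the closure in this stack of the locus of smooth, connected, simply branched covers of genus $g$ and degree $k$.

\begin{prop}\label{branch} We have $N_Q(g,k)=\int_{\overline H}e(R\pi_*x^*Q)^{-1}$, where $e$ is the equivariant Euler class.
\end{prop}
\begin{proof} The idea is to allow $y$ to have poles, so that both sides are computed by the same fundamental cycle. Put $r=2g-2-k(2h-2)$ and let $\Mb_g(\Sigma,k)\to\Sigma^{(r)}$ be the branch morphism \cite{fanP}. Choose distinct points $x_1,\ldots,x_{2m}\in\Sigma$, with $m$ large in terms of $g,k,Q$. Let $D_j=\{\Delta_j=0\}\subset\Sigma^{(r)}$ be the locus of divisors containing $x_j$. At most $r$ of the $\Delta_j$ vanish at any point.

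\emph{Step 1: ordering the fibres.} For each $j$ add marked points $p_{j1},\ldots,p_{jk}$ in turn, requiring $p_{ji}$ to be a zero of the natural section of $x^*\OO(x_j)(-\sum_{l<i}p_{jl})$. This gives a proper morphism to $\Mb_g(\Sigma,k)$ with a virtual pullback \cite{man} of degree $(k!)^{2m}$. Where $\Delta_j\neq0$ it just orders the fibre over $x_j$. Write $\NN'$ for the base change of $\NN$.

\emph{Step 2: adding poles.} The construction of $\XX$ applies also to $\Sigma$, and $\XX\to\XX_\Sigma$ is a torsor under $\LL\otimes Q$. Consider the stack of levelled curves with centres in $\Sigma$, a section of $\XX_\Sigma$, and ordered fibres. Let $\mathfrak S$ be an open neighbourhood of finite type of the image of $\NN'$ in which level $0$ is smooth and finite over $\Sigma$ and no bubble has degree $1$. On $\mathfrak S$ the map $x$ is \'etale over $x_j$ wherever $\Delta_j\neq0$.

On that open set the simple polar parts of $\LL\otimes x^*Q$ over $x_j$ form a trivial bundle of rank $2k$. Regard its basis vectors as classes in the degree $0$ hypercohomology of
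\begin{equation*}
[\LL\otimes x^*Q\to\LL\otimes x^*Q(x_j)],
\end{equation*}
placed in degrees $-1,0$. After multiplication by $\Delta_j^{M-1}$, for large $M$, they extend over $\mathfrak S$. Multiply once more by $\Delta_j$, and put
\begin{equation*}
V=\bigoplus_{j\leq m}\OO(-MD_j)^{\oplus2k},
\end{equation*}
a bundle on $\Sigma^{(r)}$ of weight $1$. We obtain a torsor under $\LL\otimes x^*Q$ depending linearly on $v\in V$. Twist $\XX$ by it. A section of the twist has polar part $\Delta_j^Mv_j$ over $x_j$ when $\Delta_j\neq0$. When $\Delta_j=0$ it is an ordinary section near $x_j$.

Let $\NN^V$ be an invariant open Deligne-Mumford substack of finite type of the stack of twisted sections whose locus $v=0$ is $\NN'$. It has a virtual class of dimension $\kappa+2km$, whose Gysin restriction to $v=0$ is $[\NN']^{\rm vir}$. Recording $v$ and the values $y(p_{ji})$ for $j>m$ gives an equivariant map
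\begin{equation*}
\Phi\!:\NN^V\to V\oplus\OO^{\oplus2km}
\end{equation*}
over $\Sigma^{(r)}$. The preimage of the zero section consists of the rescaled maps with $y=0$ on level $0$, so it is proper. Specialise the virtual class to its normal cone and push forward. We get a class $\zeta$ supported on the closure of the image of $\Phi$. After inverting the equivariant parameter every class on $\NN^V$ comes from the preimage of the zero section. Hence
\begin{equation}\label{zeta}
(k!)^{2m}N_Q(g,k)=\int_\zeta e(V).
\end{equation}

\emph{Step 3: a dimension count.} Let $C_0$ be the level $0$ part of a point of $\NN^V$. Covers $C_0\to\Sigma$ of a given topological type depend on at most $-2\chi(\OO_{C_0})-k(2h-2)$ parameters. Poles are allowed over at least $m-r$ points, so the pairs $(y,v)$ depend on $2\chi(\OO_{C_0})+k\deg Q+2km$ parameters. The total is at most $\kappa+2km$.

Now consider a bubble of level $1$. If it has a single upper node, then it lies at a ramification point of $C_0$ and forces $dy=0$ there. If it has several, its position adds at most one parameter, and $y$ must take the same value at two points. In both cases we get two conditions, and as $m$ is large the conditions for different bubbles are independent. The data just counted determine the value of $\Phi$ up to finitely many choices. So curves with bubbles have image of dimension less than $\kappa+2km$. The same holds for smooth curves with special branch divisor.

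Thus $\zeta$ is a cycle of top dimension, and can be computed over general branch divisors. There the poles stay away from the bubbles, and we may shrink $\NN^V$ by imposing the conditions in the definition of a rescaled map. By the proof of Proposition \ref{proper} it is then proper over the vector bundle of all sections $y$ with simple poles over $x_1,\ldots,x_m$. It is an isomorphism over the immersions. So $\zeta$ is the closure of the pushforward of this vector bundle.

\emph{Step 4.} Let $\overline H'\to\overline H$ be a compactification of the space of simply branched covers with ordered fibres over which the points $p_{ji}$ extend. Carry out Step 2 on $\overline H'$ with $\LL=\OO$ and the same $M$, taken large enough for both. Since the curves are reduced and finite over $\Sigma$, the bundle $V$ surjects onto $R^1\pi_*x^*Q$. So the twisted sections form a vector bundle of class $V+R\pi_*x^*Q$. It maps properly to $V\oplus\OO^{\oplus2km}$ with pushforward $\zeta$. Therefore $\int_\zeta e(V)=\int_{\overline H'}e(R\pi_*x^*Q)^{-1}$, and we conclude by \eqref{zeta}.
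\end{proof}

\begin{cor}\label{localCor} The identity \eqref{localId} holds for all $Q$.
\end{cor}
\begin{proof} The invariant $\gw_Q(g,k)$ is the integral of $e(R\pi_*x^*Q)^{-1}$ over $[\Mb_g(\Sigma,k)]^{\rm vir}$. Both there and on $\overline H$, replacing $Q$ by $Q(ax_0)$ adds $a$ copies of a fixed $K$-theory class to $R\pi_*x^*Q$. This multiplies the integrand by the $a$th power of a unipotent class. So by Proposition \ref{branch} each coefficient of \eqref{localId} is polynomial in $a$. By Lemma \ref{largeTwist} the two polynomials agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}] We use Pardon's theorem (\cite{pardon} Theorem 1.2). A curve enumeration theory assigns to each family of complex threefolds a relative virtual class on its space of compact $1$-cycles, compatibly with base change. Such a theory defines a linear functional on Pardon's Grothendieck ring of $1$-cycles, in which the product is disjoint union. The theorem says that the class of $(X,\beta)$ in this ring is a polynomial with rational coefficients in the equivariant local curve classes with $\kappa=0$ and $k\geq1$.

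Connected stable maps define such a theory, and so do rescaled maps. Indeed the constructions of Section \ref{rescSec} apply to analytic families, using Douady spaces of sections. The obstruction theory is relative to a stack smooth over the base, and properness over the space of cycles is Proposition \ref{proper}. Both theories count connected curves, so they vanish on products of two or more local curve classes. On a single local curve class the required identity is Corollary \ref{localCor}.
\end{proof}

\section{Compact case}\label{compactSec}
In this Section $X$ is again a projective Calabi-Yau threefold. We write $A\lesssim B$ for $A\leq C^{g+d}B$, with $C$ depending only on $X$ and its polarisation. The coefficient of $\lambda^{2g-2}$ in $(2\sin(\lambda/2))^{2g'-2}$ is $\lesssim1$. So by Theorem \ref{compare}, Theorem \ref{thmA} follows from the estimate
\begin{equation}\label{goal}
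|N(g,\beta)|\lesssim d^{2g}.
\end{equation}
We may replace the polarisation $\OO_X(1)$ by a fixed large multiple.

Fix a very ample line bundle $A_0$ on $Y=\PP(T_X)$, built from $\OO_Y(1)$ and $\OO_X(1)$, and a surjection $(A_0^{-4})^{\oplus\nu}\to T_X\otimes\OO_Y(1)$. On the universal stable Gauss map put $A=\omega\otimes\gamma^*A_0^4$. This is relatively ample, and nef by Lemma \ref{psiLem}. Its degree $\delta$ is $O(g+d)$. By Lemma \ref{negLem} the bundle
\begin{equation*}
E=(R^1\pi_*A^{-1})^{\oplus\nu}
\end{equation*}
is negative. By \eqref{gauss} it surjects onto $R^1\pi_*(\LL\otimes f^*T_X)$, and so onto the obstruction sheaf $\Ob$ of $\NN$ relative to $\mathfrak T$. Let $\mathfrak c\subset E$ be the obstruction cone \cite{bf}. It is an effective conic cycle of dimension $\operatorname{rk}E$, and $N(g,\beta)=\int c(E)s(\mathfrak c)$. Hence
\begin{equation}\label{first}
|N(g,\beta)|\leq\int c(E^\vee)s(\mathfrak c).
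\end{equation}

The next choices are made after $\mathfrak c$. Only their degrees, which are fixed, enter the constants. Choose general sections $s_0,\ldots,s_3$ of $\OO_X(1)$, giving a finite map $X\to\PP^3$, and put $(x,y,z)=(s_1,s_2,s_3)/s_0$. Consider the following $25$ divisors in $Y$:
\begin{enumerate}
\item[(i)] the divisors $x=0$, $x=1$, $x=\infty$;
\item[(ii)] the divisor of tangent lines killed by $s_0ds_1-s_1ds_0$;
\item[(iii)] the pullback of the ramification divisor of $X\to\PP^3$;
\item[(iv)] twenty general members of $|A_0|$, which we call hyperplanes.
\end{enumerate}
The cycle $\mathfrak c$ has finitely many components, and $\OO_X(1)$ separates as many jets as we like. So by the usual dimension counts we may assume the following for the general curve over each component.
\begin{enumerate}
\item[(G)] The curve misses $\{s_0=s_1=0\}$. Its Gauss map meets the $25$ divisors transversally, at distinct smooth points of $C$. At the points of kind (iii) the map $X\to\PP^3$ is a simple fold, lying over a smooth point of the branch surface.
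\end{enumerate}
We call these intersection points auxiliary. There are $3d$ of kind (i), $r=2g-2+2d$ of kind (ii), and $O(g+d)$ in all. We mark them, together with $m=3\delta$ free points $p_1,\ldots,p_m$. Let $n=O(g+d)$ be the total number of marked points, and let $I$ index the free points and those of kind (iv).

On $\Mb_{g,n}\times Y^I$ let $a_i$ be the class of $A_0$ on the $i$th factor, with $a_i=0$ for $i\notin I$. Define nef line bundles $\Lambda_i=2\psi_i+4a_i$ and put
\begin{equation*}
E'=\bigoplus_{i\leq m}(\Lambda_i^{-1})^{\oplus\nu},\qquad \eta=\prod_{i\leq m}\Lambda_i(1+\Lambda_i)^\nu.
\end{equation*}
Over marked Gauss maps, a vector of $E'$ is a collection of simple polar parts of $(A^{-1})^{\oplus\nu}$ at the $p_i$. So the connecting homomorphism gives a map $E'\to E$.

Take a component of $\mathfrak c$, and let $\delta_v$ be the degrees of $A$ on the components of its general curve. Order the points on each of the $25$ divisors in all possible ways, and let the $p_i$ vary with exactly $3\delta_v$ of them on the $v$th component. Since $\omega\otimes A$ has degree at most $2\delta_v$ there, $E'\to E$ is generically onto. Take the closure of the generic preimage of our component. Summing over the components of $\mathfrak c$, with their multiplicities, and pushing forward, we get a conic cycle $\mathfrak c'\subset E'$ over $\Mb_{g,n}\times Y^I$.

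\begin{lem}\label{marking} We have $n!\,|N(g,\beta)|\lesssim\int\eta\,s(\mathfrak c')$.
\end{lem}
\begin{proof} Close up the above families of markings in $\NN\times_{\Mb_g(Y)}\Mb_{g,n}(Y)$. We claim that over the closure the marked curves are stable. A curve in the fivefold $Y$ lies in at most four of our hyperplanes, and a point lies in at most five. So a component which is not contracted by $\gamma$ meets the hyperplanes not containing it in at least four distinct points. Each of these is a node or a limit of auxiliary points. This proves the claim.

Thus $\psi_i$ is the pullback of $\omega$ from the unmarked Gauss map plus an effective boundary divisor. It follows that $E'\to E$ is regular on the closure. It also follows that $\Lambda_i-A|_{p_i}$ is the sum of a nef class and an effective boundary divisor.

The class $\prod_{i\leq m}A|_{p_i}$ has degree
\begin{equation*}
m!\prod_v\frac{\delta_v^{3\delta_v}}{(3\delta_v)!}\,\prod_{l=1}^{25}n_l!\ \geq\ 3^{-m}\,m!\prod_ln_l!\ \geq\ 78^{-n}\,n!
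\end{equation*}
on the markings of a general curve, where $n_l$ is the number of points on the $l$th divisor. Apply Lemma \ref{graphLem} with this class, replace each $A|_{p_i}$ by $\Lambda_i$, and use \eqref{first}.
\end{proof}

We now exhibit $\mathfrak c'$ inside the limit of an algebraic family of smooth covers of $\PP^1$.

\begin{definition}\label{solution} A configuration consists of
\begin{enumerate}
\item[$\bullet$] a smooth $n$-pointed curve of genus $g$ with a map $x$ of degree $d$ to $\PP^1$, whose fibres over $0,1,\infty$ and ramification points are the marked points of kinds (i) and (ii);
\item[$\bullet$] rational functions $y,z$, with at most simple poles at the $p_i$ and at the poles of $x$, and no others;
\item[$\bullet$] points $o_i\in Y$ for $i\in I$, and a vector $(w_i)\in E'$.
\end{enumerate}
These are required to satisfy the following equations.
\begin{enumerate}
\item The equation of the branch surface, evaluated on $(x,y,z)$, vanishes to second order at the points of kind (iii).
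\item For $i\in I$ the functions $x,y,z,dy/dx,dz/dx$ have the same values at $o_i$ as at the $i$th marked point. At a free point we first remove from $y,z$ their polar parts with respect to the coordinate $x$.
\item For points of kind (iv), $o_i$ lies on the corresponding hyperplane.
\item The polar part of $(y,z)$ at $p_i$ is the normal component of $w_i$.
\end{enumerate}
\end{definition}
Let us explain (4). The vector $w_i$ gives an element of $T_{p_i}^{\otimes2}\otimes\operatorname{Hom}(o_i,T_X)$, and $dx$ identifies $T_{p_i}$ with the line $o_i$. We get an element $(b_x,b_y,b_z)$ of $T_{p_i}\otimes T_X$. Its normal component is $(b_y-y'b_x,\,b_z-z'b_x)$, where $y',z'$ are the slopes of $o_i$.

\begin{lem}\label{limit} There is a union $W$ of irreducible components of the space of configurations, of the same dimension as $\mathfrak c'$, such that $\mathfrak c'$ is a subcycle of the limit as $t\to0$ of the pushforward of $W$ to $E'$ rescaled by $t^{-1}$.
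\end{lem}
\begin{proof} Let $\NN^\circ$ be the stack of marked rescaled maps for which (G) holds, the $p_i$ are distinct smooth points off the $25$ divisors and the trivial cylinders, and $E'\to E$ is onto. It contains the generic points used to define $\mathfrak c'$. Fix a point of $\NN^\circ$ and small discs around the $p_i$. Over these discs the rescalings of $x,y,z$ are coordinates on $\XX$.

Let $U$ be the analytic germ parametrising deformations of the levelled curve, its centres and the $p_i$, together with a section of $\XX$ outside smaller discs. We require the rescaled coordinates to extend over the discs, $x$ holomorphically and $y,z$ with at most a simple pole at $p_i$. The polar parts give a section $e$ of
\begin{equation*}
G=\bigoplus_{i\leq m}(\LL\otimes T_C)_{p_i}^{\oplus2}
\end{equation*}
whose zero scheme is $\NN^\circ$. The auxiliary points extend over $U$ by transversality, and (2) defines the points $o_i$ on $U$.

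The obstructions of $U$ relative to $\mathfrak T$ lie in the cokernel of the connecting map $G\to\Ob$. Polar parts of $\LL\otimes f^*T_X$ along the image of $\alpha$ vanish in $\Ob$, because they come from deformations of $C$. So the surjection $E'\to\Ob$ factors through the normal component $\varphi\!:E'\to G$. Hence $U$ is smooth over $\mathfrak T$. In particular it is reduced and its smooth curves are dense. Moreover $(U,e)$ is a Kuranishi chart, so the normal cone of $\{e=0\}$ is the obstruction cone in $G$.

The map $\varphi$ is onto, and it extends over $U$ by the formula given above. Put $U^+=\{e=\varphi(w)\}\subset E'|_U$. The limit of $t^{-1}U^+$ is the preimage of the normal cone under $\varphi$. This is the preimage of $\mathfrak c$ in $E'$.

A point of $U^+$ with smooth curve is a configuration. Conversely every nearby configuration lies in $U^+$. Indeed $(x,y,z)$ lifts to $X$ where the projection is \'etale. At a fold a lift is a square root of the equation of the branch surface, and this exists by (1). So the Zariski closure of the smooth locus of $U^+$ is a union of components of the space of configurations. Let $W$ be the union of all the components obtained in this way.

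It remains to see that the germs at distinct points of $\NN^\circ$ give distinct branches of $W$, so that their multiplicities add. A configuration determines its lift to $X$, through the $o_i$. It also determines $(\LL,\epsilon)$, through $dx$ and the marked points. So a sequence of configurations determines the limiting Gauss map, and by (L4) the limiting levelled curve. By the proof of Proposition \ref{proper} it converges to at most one point of $\NN^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}] Every component of the limit in Lemma \ref{limit}, taken in $\PP(E'\oplus\OO)$, contributes nonnegatively to the integral of $\eta(1-\xi)^{-1}$. So by Lemmas \ref{marking} and \ref{limit} the estimate \eqref{goal} follows from
\begin{equation}\label{last}
\int_{\overline W}\frac{\eta}{1-\xi}\lesssim n!\,d^{2g}.
\end{equation}

Let $S'\subset S$ be the closure of the locus of marked covers in Definition \ref{solution}. It is a union of components of the zero locus of $3d+r$ sections, of classes $h_i$ and $\psi_i+2h_i$. By \eqref{bezout} and Proposition \ref{volume}, every monomial in the $\Psi_i$ has degree $\lesssim n!\,d^{2g}$ on $S'$. Since three fibres are marked, the marked curves over $S'$ are stable.

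Let $D$ be the sum of all the marked points. Then $K=\omega(D)$ is nef and relatively ample. Write
\begin{equation*}
y=\theta_y\,(dx/x)^2,\qquad z=\theta_z\,(dx/x)^2,
\end{equation*}
so that $\theta_y,\theta_z$ are sections of $\omega^{-2}(2D)=K^{-2}(4D)$. Over smooth curves these sections form the kernel $\mathcal K$ of the surjection
\begin{equation*}
P=\pi_*\big(K^{-2}(4D)/K^{-2}\big)\longrightarrow R^1\pi_*K^{-2}.
\end{equation*}
The target is negative by Lemma \ref{negLem}. The bundle $P$ is filtered by line bundles of classes $-j\psi_i$, $1\leq j\leq4$, so it is negative too.

Regard $W$ as a subvariety of the closure $M$ of $\mathcal K^{\oplus2}\oplus E'$ in $\PP(P^{\oplus2}\oplus E'\oplus\OO)$, over $S'\times Y^I$. Linear projection only decreases the hyperplane class. So in \eqref{last} we may take $\xi$ to be the hyperplane class of this larger bundle.

The bundle $P$ records the Laurent coefficients of $\theta$ of orders $-2,\ldots,1$ at each marked point. These suffice to express the restrictions on the poles of $y,z$ and the equations (1)--(4). Thus $W$ is a union of components of a locus defined by a bounded number of equations at each marked point. Each equation is a rational expression of bounded degree in a bounded jet of $x$, these coefficients, $o_i$ and $w_i$. It does not depend on a local coordinate on $C$, once the previous equations hold. After clearing denominators it is a section of a line bundle whose class is a combination of $\psi_i,h_i,a_i,\xi$ with bounded coefficients. So \eqref{bezout} gives a constant $b$ with
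\begin{equation*}
\int_{\overline W}\frac{\eta}{1-\xi}\leq\int_M\frac{\eta}{1-\xi}\prod_{i=1}^n\big(1+b(\Psi_i+a_i+\xi)\big)^b.
\end{equation*}

Powers of $\xi$ push forward to components of $s(\mathcal K^{\oplus2}\oplus E')$. By Lemma \ref{graphLem} we may replace this class by
\begin{equation*}
s(P^{\oplus2}\oplus E')=\prod_{i\leq n}\prod_{j=1}^4(1-j\psi_i)^{-2}\prod_{i\leq m}(1-\Lambda_i)^{-\nu}.
\end{equation*}
There are $O(g+d)$ factors in all, and the dimension is $O(g+d)$. So the result is bounded by a combination of monomials in the $\Psi_i$ and $a_i$ whose coefficients have sum $\lesssim1$. Each monomial has degree $\lesssim n!\,d^{2g}$ on $S'\times Y^I$. This proves \eqref{last}.
\end{proof}

\section{Tau functions}\label{tauSec}
Let $L$ be as in the Introduction, and let $X\to X_0$ be the associated contraction. Call a class $(n,\beta)$, or $\beta$, light if $L\cdot\beta=0$, and heavy otherwise.

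\begin{lem}\label{flop} There is a constant $a$ such that each heavy class $\beta$ with $\gw(g,\beta)\neq0$ for some $g$ has degree at most $a\,L\cdot\beta$.
\end{lem}
\begin{proof} Let $H$ be the polarisation. By \cite{kollar} a sequence of flops over $X_0$ leads to a smooth projective threefold $X^+$ on which $-H$ is nef over $X_0$. By the base point free theorem $aL-H$ is nef on $X^+$ for large $a$. Li and Ruan \cite{lr} prove that a flop preserves the invariants, in all genera, of the classes outside the flopped ray. So $\beta$ is effective on $X^+$, and $(aL-H)\cdot\beta\geq0$.
\end{proof}

\begin{lem}\label{light} Only finitely many light classes have $\gv(0,\beta)\neq0$. The light classes make the same contribution to $F_g$ and to $\tau_g$.
\end{lem}
\begin{proof} A neighbourhood of the exceptional locus deforms to a threefold whose compact curves are finitely many disjoint $(-1,-1)$-curves \cite{friedman}. By \cite{fabP} such a curve, of class $\beta$, contributes to $F_g$ the left hand side of the Lipschitz formula
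\begin{equation}\label{lipschitz}
\frac{|B_{2g}|}{2g(2g-2)!}\sum_{k\geq1}k^{2g-3}e^{2\pi ikv_\beta}=\frac{B_{2g}}{2g(2g-2)}\sum_{n\in\Z}\big(2\pi(v_\beta-n)\big)^{2-2g}.
\end{equation}
Again by \cite{fabP}, the constant maps contribute
\begin{equation}\label{constant}
\gw(g,0)=-\chi(X)\frac{B_{2g}}{2g(2g-2)}\sum_{n\geq1}(2\pi n)^{2-2g}.
\end{equation}
These are the light terms of \eqref{tau}, as in \cite{brid} Section 6.3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}] By Theorem \ref{thmA} and M\"obius inversion $\gv(0,\beta)$ grows at most exponentially. Using \eqref{lipschitz} and Lemma \ref{light} we can write $F_g-\tau_g$ as a series in the $e^{2\pi iv_\beta}$ over heavy effective classes. By Theorem \ref{thmA} its coefficients are $\lesssim d^{2g}$. The number of effective classes of degree $d$ grows polynomially. By Lemma \ref{flop} those which occur satisfy $\Im v_\beta\geq\rho d/a$. Hence
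\begin{equation*}
|F_g-\tau_g|\leq\sum_{d\geq1}C^{g+d}d^{2g}e^{-2\pi\rho d/a}\leq C^g(2g)!\Big(\frac{a}{\pi\rho}\Big)^{2g}\sum_{d\geq1}C^de^{-\pi\rho d/a}.
\end{equation*}
The last sum is at most $1$ for large $\rho$. The same estimate applies to the heavy parts of $F_g$ and $\tau_g$ separately. This proves (1), and shows that the heavy part of $\widehat F$ is holomorphic for $|\zeta|<c\rho$.

Heavy active classes have $|Z|\geq\rho$, so for $c\leq4\pi^2$ they do not occur in the sum in (2). It remains to compute the Borel transform of the light part, which is done as for the conifold \cite{ps}. Put
\begin{equation*}
\phi(u)=\sum_{g\geq2}\frac{B_{2g}}{2g(2g-2)!}u^{2g-2}=\frac1{u^2}-\frac1{12}-\frac{1}{4\sinh^2(u/2)}.
\end{equation*}
By Lemma \ref{light} the light part of $\widehat F$ is
\begin{equation*}
\frac1{2\zeta}\sum_{\gamma\text{ light}}\Omega(\gamma)\,\phi\Big(\frac{\zeta}{2\pi Z(\gamma)}\Big).
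\end{equation*}
Since $\phi(u)=O(u^2)$, and $\sum|\Omega(\gamma)||Z(\gamma)|^{-2}$ converges over the light classes, this is meromorphic on $\C$. The pair $\pm\gamma$ contributes poles at $A=\pm4\pi^2ikZ(\gamma)$, $k\geq1$. Up to holomorphic terms its contribution near such a point is
\begin{equation*}
\frac{\Omega(\gamma)}{4\pi^2k^2}\,\frac{A^2}{\zeta(\zeta-A)^2}\equiv\frac{\Omega(\gamma)}{4\pi^2k^2}\left(\frac{A}{(\zeta-A)^2}-\frac1{\zeta-A}\right).
\end{equation*}
Summing over $k\gamma=\alpha$ gives $\dt(\alpha)$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}] When $L$ is ample the light part of $F_g$ is \eqref{constant}. By Euler's formula for $B_{2g}$ this has the stated asymptotics. The heavy part is at most $(2g)!(c\rho)^{-2g}$, which is absorbed in the error term once $c\rho>8\pi^2$.
\end{proof}

\end{document}
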